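\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Ln}{\mathcal L}
\newcommand{\Nn}{\mathcal N_n}
\newcommand{\Ac}{\mathcal S}

\begin{document}

\title{The droplet singularity of the square lattice Ising model and its exact amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At every temperature below the critical one, the $n$-th derivative of the free energy of the square lattice Ising model with respect to the magnetic field, taken at zero field, is shown to be asymptotic to $(-1)^n\frac{W}{4\pi^2}\,n!\,(n-2)!\,(2\M/W)^n$. Here $\M$ is the spontaneous magnetisation and $W$ is the area of the Wulff shape. This is Langer's droplet formula in its large order form, with the amplitude that Voloshin predicted in field theory. In particular the field expansion diverges throughout the ordered phase. The proof reduces the derivative to a sum over one large cluster of the dual model, which is evaluated by cutting the cluster into four renewal chains.
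\end{abstract}

\maketitle

\section{The Field Expansion below the Critical Temperature}
\label{FE}

The isotropic Ising model in a magnetic field gives the spins $\sigma_x\in\{-1,1\}$ of an $N\times N$ square lattice the probability
\begin{equation}
 \frac{1}{Z_N(h)}\exp\Big(K\sum_{\langle xy\rangle}\sigma_x\sigma_y+h\sum_x\sigma_x\Big),
\end{equation}
the first sum being over nearest neighbours. Apart from a factor $-k_BT$ its free energy is $f(h)=\lim N^{-2}\log Z_N(h)$. We put $s=\sinh 2K$ and work throughout in the ordered phase $s>1$. Averages $\langle\cdot\rangle$ refer to the state obtained by letting $N\to\infty$ and then $h\to0^+$.

The first derivative of $f$ at the origin is the spontaneous magnetisation of Onsager and Yang \cite{Ya},
\begin{equation}
 \M=f'(0^+)=(1-s^{-4})^{1/8}.
\label{magnet}
\end{equation}
The connected correlations decay exponentially, uniformly in $h\geq0$. Hence \cite{Le} $f$ is infinitely differentiable on $[0,\infty)$, and its higher derivatives are absolutely convergent sums of zero field correlations,
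\begin{equation}
 \chi_n:=f^{(n)}(0^+)=\sum_{x_2,\ldots,x_n}\langle\sigma_0;\sigma_{x_2};\ldots;\sigma_{x_n}\rangle .
\label{chi}
\end{equation}
For $n=2$ the summand is given by the form factor expansion of Wu, McCoy, Tracy and Barouch \cite{WMTB}, which on the diagonal was expressed through two Fredholm determinants by Witte and Forrester \cite{WF}. Expansions of this kind exist for every $n$ \cite{MTW}. They have not, however, yielded the growth of $\chi_n$ with $n$, and it is this growth which governs the passage from the zero field solution to the model in a field.

The expected answer comes from the droplet theory of Andreev \cite{An}, Fisher \cite{Fi} and Langer \cite{La}. A small negative field $h=-u$ makes large droplets of reversed spins unstable, and the critical droplet should give $f$ an imaginary part of size $Bu\,e^{-h_0/u}$. The power of $u$ here is due to G\"unther, Nicole and Wallace \cite{GNW}. A formal use of Cauchy's theorem then predicts
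\begin{equation}
 \frac{\chi_n}{n!}\mathop{\sim}\limits_{n\to\infty}\frac{(-1)^n}{\pi}\int_0^\infty Bu\,e^{-h_0/u}\frac{du}{u^{n+1}}
 =(-1)^n\frac{B}{\pi}\,(n-2)!\,h_0^{1-n},
\label{langer}
\end{equation}
which was compared with series data in \cite{LW}. The constant $h_0$ is fixed by the Wulff construction. For the amplitude, Voloshin's calculation of false vacuum decay \cite{Vo} gives $B=\M/2\pi$ in the scaling limit, and this is supported by the numerical work of Fonseca and Zamolodchikov \cite{FZ}. A perturbative transfer matrix calculation on the lattice by Rutkevich \cite{Ru} gave instead $B=\pi\M/18$.

The closest rigorous result known to us is the theorem of Isakov \cite{Is}, generalised by Friedli and Pfister \cite{FP}. It states that at sufficiently low temperature $|\chi_n|$ grows like $(n!)^2$ up to exponential factors. (For recent work on droplets as an obstruction to an exact solution in a field see \cite{LT}.) The probability of a large droplet is known to exponential order at low temperature \cite{DKS} and in the whole ordered phase \cite{IS}. Asymptotics which include the prefactor were obtained for self-avoiding polygons by Hryniv and Ioffe \cite{HI}.

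Our main result establishes (\ref{langer}) at all temperatures below the critical one, and determines both constants. Define the Wulff shape and its area by
\begin{equation}
 \W=\{t\in\R^2:\cosh t_1+\cosh t_2\leq s+s^{-1}\},\qquad W={\rm area}(\W).
\label{wulff}
\end{equation}

\begin{proposition}\label{Main}
For every $s>1$,
\begin{equation}
 \chi_n\mathop{\sim}\limits_{n\to\infty}(-1)^n\,\frac{W}{4\pi^2}\;n!\,(n-2)!\,\Big(\frac{2\M}{W}\Big)^n .
\label{main}
\end{equation}
That is, (\ref{langer}) holds with $h_0=W/2\M$ and $B=\M/2\pi$.
\end{proposition}

\begin{corollary}
For every $s>1$ the Taylor series of $f$ at $0^+$ has zero radius of convergence, so that $f$ cannot be continued analytically from $h>0$ through $h=0$.
\end{corollary}

The proof occupies the rest of the paper. In Section \ref{CS} we pass to the dual random cluster model and define a sum over single droplets. In Section \ref{RS} we give long clusters an exact renewal structure. Here we follow the Ornstein--Zernike theory of Campanino,Ioffe and Velenik \cite{CIV}, but supply proofs because we need it for closed loops. The droplet sum is evaluated in Section \ref{DS}, using area tilted walks as in \cite{DH,HI}. Finally in Section \ref{MC} we relate that sum to the $n$-th moment of the magnetisation of a box whose side is of order $n$, and pass from the moment to the cumulant. This last step takes the place of the low temperature expansion in \cite{Is,FP}.

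\section{Clusters and their Skeletons}
\label{CS}

The letters $c,C$ denote positive constants, which may depend on $K$ and on parameters already fixed. We write $B_r(x)=x+[-r,r]^2$ and $x^\perp=(-x_2,x_1)$.

\subsection{The random cluster representation}
Place the spins on the faces of $\Z^2$. Let $\phi$ be the random cluster measure on $\Z^2$ with weight $2$ for each cluster and $\alpha=\coth K-1$ for each open edge; see \cite{Gr} for its basic properties. It represents the dual, high temperature, model and its clusters are finite. For a finite connected graph $\Cl=(V,E)$ let $\phi(\Cl)$ be the probability that $\Cl$ is a cluster. The \emph{holes} of $\Cl$ are the $|E|-|V|+1$ bounded components of $\R^2\setminus\Cl$, and $A$ is their total area. Give each hole of each cluster an independent uniform sign. Let $\sigma^{\Cl}_x$ be the sign of the hole of $\Cl$ containing the face $x$, and $+1$ if there is none. By duality and the Edwards--Sokal coupling, $\sigma_x=\prod_{\Cl}\sigma_x^{\Cl}$ has the law $\langle\cdot\rangle$.

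We require two known results. The first is exponential decay with wired boundary conditions \cite{DRT},
\begin{equation}
 \phi^{\rm wired}_{B_r(0)}\big(0\leftrightarrow\partial B_r(0)\big)\leq Ce^{-cr}.
\label{wired}
\end{equation}
The second is the exact decay rate of the high temperature correlations \cite{MW,BD},
\begin{equation}
 e^{-\tau(x)-{\rm o}(|x|)}\leq\phi(0\leftrightarrow x)\leq e^{-\tau(x)},\qquad \tau(x)=\max_{t\in\W}t\cdot x .
\label{tau}
\end{equation}
On the diagonal this is the decay $s^{-2n}$ of the leading form factor $f^{(1)}_{n,n}$ of \cite{WF} at the dual coupling. The curve $\partial\W$ is analytic, has positive curvature and has the symmetries of the square. Lengths of curves will be measured in the norm $\tau$, and we put $m=\tau(1,0)$.

Let $\phi_V$ be $\phi$ with all edges meeting $V$ closed. Given that $\Cl$ is a cluster, the other clusters have the law $\phi_V$. The bound (\ref{wired}) persists when edge weights are lowered. Two such measures whose weights agree in a finite region can be coupled, whatever the conditions outside, so as to agree off the boundary cluster of a sample of the wired measure of the region. It follows that spin covariances under $\phi_V$ decay exponentially, uniformly in $V$. It also follows that the probability $\mu_V(x)$ that $x$ lies in no hole under $\phi_V$ satisfies
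\begin{equation}
 \mu_\emptyset(x)=\M,\qquad |\mu_V(x)-\mu_{V'}(x)|\leq Ce^{-cr}\quad\text{if } V\cap B_r(x)=V'\cap B_r(x).
\label{mu}
\end{equation}
A further consequence is \emph{ratio mixing} \cite{Al}: the $\phi_V$-probability of an event on a set $D$ of edges changes by a factor $\exp{\rm O}(|D|^2e^{-cr})$ on conditioning the edges at distance $\geq r$ from $D$. Indeed the coupling shows that the odds of one edge of $D$, given the others, change by a factor $\exp{\rm O}(|D|e^{-cr})$, and any two configurations on $D$ differ by at most $|D|$ single edge changes.

\subsection{Skeletons}
\begin{proposition}[cf.\ \cite{CIV}]\label{Skel}
Given $\epsilon>0$, let $\ell$ be large. To each cluster one can assign a tree $T$ made of line segments, within Hausdorff distance $C\ell$ of the cluster, whose length $\Ln$ satisfies, for all $V,x,u$,
\begin{equation}
 \phi_V(x\text{ is the lexicographically first vertex of a cluster with }\Ln\geq u)\leq Ce^{-(1-\epsilon)u}.
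\label{skel}
\end{equation}
\end{proposition}
\begin{proof}
Let $U_r(y)$ be the set of lattice points within $\tau$-distance $r$ of $y$, let $\ell'=\ell+\sqrt\ell$, and put $y_0=x$. Given $y_0,\ldots,y_i$ put $D_i=\bigcup_{j\leq i}U_{\ell'}(y_j)$. Look for a vertex $y\notin D_i$ of the cluster, adjacent to some $U_{\ell'}(y_j)$, from which an open path avoiding $D_i$ leaves $U_\ell(y)$. Take $j$ as small as possible, let $y_{i+1}$ be the first such $y$, and join it to $y_j$. When no such $y$ remains, every vertex of the cluster is within $\tau$-distance $3\ell$ of some $y_i$.

The index $j$ never decreases, so there are at most $(C\ell)^k$ possible sequences with $k$ segments. The connection required at $y_{i+1}$ is an increasing event of probability at most $C\ell e^{-\ell}$, by (\ref{tau}). It involves ${\rm O}(\ell^2)$ edges, at distance $\geq c\sqrt\ell$ from those of the earlier connections. By ratio mixing a given sequence has probability at most $(C\ell e^{-\ell})^k$. Since $\Ln\leq k(\ell'+C)$ we obtain (\ref{skel}).
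\end{proof}

We call $T$ the skeleton, and note that $|V|\leq C\ell(\Ln+\ell)$.

\begin{proposition}\label{Iso}
Along any sequence of clusters with $\Ln/\ell\to\infty$ we have $\limsup 4WA/\Ln^2\leq1$. If $4WA/\Ln^2\to1$, then suitable translates of $(2W/\Ln)\,\Cl$ converge to $\partial\W$ in the Hausdorff metric.
\end{proposition}
\begin{proof}
We argue by compactness, as in \cite{Ce}. After rescaling by $2W/\Ln$ and translating, a subsequence of the skeletons, and so of the clusters, converges to a continuum $\mathcal K$. Length is lower semicontinuous on continua (Go{\l}ab's theorem \cite{AT}), so $\mathcal K$ has length at most $2W$. Let $\Omega$ be the union of the bounded components of $\R^2\setminus\mathcal K$. The upper limit of the rescaled areas is at most $|\Omega|$, and $\partial\Omega\subset\mathcal K$. By Wulff's theorem \cite{FM} the perimeter of $\Omega$ is at least $2\sqrt{W|\Omega|}$, with equality only if $\Omega$ is homothetic to $\W$ up to a null set. Hence $|\Omega|\leq W$. In the case of equality $\mathcal K$ contains a translate of $\partial\W$. This uses up its length, and being connected it has no other points.
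\end{proof}

\subsection{Fluctuations of the magnetisation}
Let $\Lambda$ be a rectangle of faces whose sides lie between $L$ and $2L$, and put $X_\Lambda=\sum_{x\in\Lambda}(\sigma_x-\M)$. Given a cluster $\Cl$ and its signs, the mean of $X_\Lambda$ is $-2\M a_\Lambda$, where
\begin{equation}
 a_\Lambda=\#\{x\in\Lambda:\sigma^{\Cl}_x=-1\}+\frac1{2\M}\sum_{x\in\Lambda}\sigma_x^{\Cl}\big(\M-\mu_V(x)\big).
\label{area}
\end{equation}
The same expression with $\Lambda$ replaced by the whole lattice is the \emph{effective area} $a$. By (\ref{mu}) the second term is ${\rm O}(|V|)$, so that $|a|,|a_\Lambda|\leq\bar a:=A+C_0|V|$ with $C_0=C_0(K)$.

\begin{proposition}\label{Bulk}
Condition on a signed cluster $\Cl$, or on nothing, and let $X'$ be $X_\Lambda$ less its conditional mean. Then uniformly in $\Cl$
\begin{equation}
 \Pb(|X'|\geq u)\leq C\exp\big(-c\min(u^2/L^2,\sqrt u)\big).
\label{tail}
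\end{equation}
If $L\to\infty$ and $|V|={\rm O}(L)$, then $|\Lambda|^{-1/2}X'$ is asymptotically normal with variance $\chi_2$.
\end{proposition}
\begin{proof}
Put $r=L^{1/10}$. Call a cluster other than $\Cl$ \emph{large} if its diameter exceeds $r$ and it encloses a face of $\Lambda$, and let $\Ln_{\rm tot}$ be the sum of $\Ln$ over the large clusters. By (\ref{skel}) the mean of the sum of $e^{(1-2\epsilon)\Ln}$ over large clusters is ${\rm o}(1)$, uniformly over all the measures $\phi_{V'}$. So with probability tending to one there are none. Expanding $\prod(1+e^{(1-2\epsilon)\Ln})$ and conditioning on one cluster at a time also gives
\begin{equation}
 \E\,e^{(1-2\epsilon)\Ln_{\rm tot}}\leq 1+{\rm o}(1).
\label{total}
\end{equation}
Removing the signs of the large clusters changes $X_\Lambda$ by at most $C\Ln_{\rm tot}^2$. This accounts for the term $\sqrt u$ in (\ref{tail}).

Let $\tilde\sigma_x$ be the product of the signs due to the other clusters of diameter $\leq r$. It depends only on edges and signs within distance $r+1$ of $x$. Tile $\Lambda$ by squares of side $r$, coloured periodically with $25$ colours. By ratio mixing the joint law of the squares of one colour has density $1+{\rm o}(1)$ with respect to the product law. A centred sum over part of a square is bounded by $2r^2$ and has variance ${\rm O}(r^2)$. H\"older's inequality over the colours thus gives, for every $D\subset\Lambda$,
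\begin{equation}
 \E\exp\Big(\theta\sum_{x\in D}(\tilde\sigma_x-\E\tilde\sigma_x)\Big)\leq Ce^{C\theta^2L^2},\qquad|\theta|\leq r^{-2}.
\label{bern}
\end{equation}
Applied to the two sets where $\sigma^{\Cl}=\pm1$ this proves (\ref{tail}), since $u/r^2\geq\sqrt u$ for $u\geq L$.

For the limit law use squares of side $L^{1/4}$ separated by corridors of width $5r$. Discard the corridors and the squares within $5r$ of $\Cl$. These contain ${\rm o}(L^2)$ faces and so have variance ${\rm o}(L^2)$. Up to ${\rm o}(1)$ in total variation the sums over the remaining squares are independent, and up to sign have the same law as under $\phi$. Each is ${\rm O}(L^{1/2})$ and has variance $(\chi_2+{\rm o}(1))L^{1/2}$, so Lindeberg's theorem applies.
\end{proof}

\subsection{The droplet sum}
With a prime denoting a sum over clusters modulo translation, and $\E$ the average over the signs, define
\begin{equation}
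 S_n={\sum_{\Cl}}'\phi(\Cl)\,\E|a|^n,\qquad \bar S_n={\sum_{\Cl}}'\phi(\Cl)\,\bar a^{\,n},\qquad \Nn=\Big(\frac{n^2}{e^2W}\Big)^n .
\end{equation}
Both sums are finite by (\ref{skel}). The curve $\gamma_n=(n/W)\,\partial\W$ has length $2n$ and encloses the area $n^2/W$.

\begin{corollary}\label{Coarse}
Let $\epsilon_1>0$ and let $\ell$ be large. With an error ${\rm O}(e^{-cn}\Nn)$ the sum $\bar S_n$ may be restricted to clusters which have $|\Ln-2n|\leq\epsilon_1n$, have $|A-n^2/W|\leq\epsilon_1n^2$, and lie within Hausdorff distance $\epsilon_1n$ of a translate of $\gamma_n$. In $S_n$ we may require in addition that $|a-n^2/W|\leq\epsilon_1n^2$.
\end{corollary}
\begin{proof}
By (\ref{skel}) the terms with $\Ln=2yn+{\rm O}(1)$, and with $\bar a$ or $|a|$ at most $\theta\Ln^2/4W$, contribute at most
\begin{equation}
 e^{{\rm o}(n)}\big(\theta y^2e^{2-2(1-\epsilon)y}\big)^n\,\Nn .
\label{rate}
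\end{equation}
Proposition \ref{Iso} allows us to take $\theta\leq1+{\rm o}(1)$, and $ye^{1-y}<1$ for $y\neq1$. For small $\epsilon$ only a prescribed neighbourhood of $\theta=y=1$ therefore matters. Now use the second part of Proposition \ref{Iso}.
\end{proof}

The next statement is the core of the paper, and will be proved in Sections \ref{RS} and \ref{DS}.

\begin{proposition}\label{Drop}
As $n\to\infty$ we have $\displaystyle S_n\sim\frac{W}{2\pi n}\,\Nn$ and $\bar S_n={\rm O}(S_n)$.
\end{proposition}

\section{Renewal Structure of a Long Cluster}
\label{RS}

\subsection{Decorated clusters}
We first make the weight of a cluster exactly multiplicative, by a positive expansion of the kind used in \cite{IST,OV}. We have
\begin{equation*}
 \phi(\Cl)=\alpha^{|E|}2^{1-|V|}\,\phi(\text{all edges meeting $V$ are closed}).
\end{equation*}
Let $\phi_{V,u}$ give these edges the weight $u\alpha$. Differentiation in $u$ shows that the logarithm of the last factor is $\sum_{x\in V}\psi(x,V)$, where
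\begin{equation*}
 \psi(x,V)=-\sum_{e\ni x}\frac1{|e\cap V|}\int_0^1\phi_{V,u}(e\text{ is open})\,\frac{du}{u}.
\end{equation*}
Given the other edges, $e$ is open with probability $u\alpha/(1+u\alpha)$ or $u\alpha/(2+u\alpha)$, according as its ends are joined or not. So $\psi$ is bounded, and by the coupling it changes by ${\rm O}(e^{-cr})$ when $V$ is altered outside $B_r(x)$. Let $\psi_r(x,V)$ be the infimum of $\psi$ over such alterations. Then $\psi_0$ is a constant. For $r\geq1$ the difference $\Phi_r=\psi_r-\psi_{r-1}$ depends only on $V\cap B_r(x)$, and $0\leq\Phi_r\leq Ce^{-cr}$.

For each $x\in V$ and $r\geq1$ attach the box $B_r(x)$ to $\Cl$ independently with probability $1-e^{-\Phi_r(x,V)}$. A cluster together with its signs and boxes is an \emph{animal} $\Gamma$. As a subset of the plane $\Gamma$ includes the boxes. Its probability is
\begin{equation}
 \phi(\Gamma)=(\alpha/2)^{|E|}e^{\psi_0|V|}\prod_{B_r(x)\text{ attached}}\big(e^{\Phi_r(x,V)}-1\big),
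\label{animal}
\end{equation}
and this is invariant under the symmetries of the lattice.

Let $J_0=\{x:|x_2|\leq x_1/2\}$, let $J_i$ be its rotation through $i\pi/2$, and let $Y_i=J_i+J_{i+1}$, with indices modulo $4$. Below $Y$ is one of these eight convex cones, and $y\pm Y$ means $(y+Y)\cup(y-Y)$.

\begin{definition}
Let $\varrho\leq\infty$. A vertex $y$ of a cluster or animal $\Gamma$ is a \emph{$(Y,\varrho)$-point} if $\Gamma\cap B_\varrho(y)\subset y\pm Y$. A \emph{$Y$-bridge} from $y$ to $y'\neq y$ is an animal which has $y,y'$ as vertices and lies in $(y+Y)\cap(y'-Y)$. It is a \emph{block} if it has no $(Y,\infty)$-point besides $y$ and $y'$.
\end{definition}

Every bridge is a concatenation of blocks in exactly one way, and any blocks may be concatenated. By (\ref{animal}) the weight $w(\Gamma)=e^{-\psi_0}\phi(\Gamma)$ is multiplicative under concatenation.

\subsection{Cone points}
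A tree with little excess length is nearly straight as seen from most of its points.

\begin{proposition}\label{Tree}
Let $\theta$ be a $1$-Lipschitz function on a tree $T$ with path metric $d_T$. Suppose that the length of $T$ exceeds that of the interval $\theta(T)$ by at most $\Delta$, and let $0<\kappa<1$. Then outside a set of levels $u$ of measure $C\Delta/\kappa$, every $y$ with $\theta(y)=u$ satisfies
\begin{equation}
 |\theta(x)-\theta(y)|\geq(1-\kappa)\,d_T(x,y)\quad\text{for all }x\in T.
\label{straight}
\end{equation}
\end{proposition}
\begin{proof}
The image of length under $\theta$, less Lebesgue measure on $\theta(T)$, is a positive measure $\nu$ of mass at most $\Delta$. Suppose (\ref{straight}) fails, and let $I\ni u$ be the range of $\theta$ on the path from $y$ to $x$. Since $d_T(x,y)\geq2|I|-|\theta(x)-\theta(y)|$ we have $|I|<(1-\kappa/2)d_T(x,y)$. Hence $\nu(I)\geq d_T(x,y)-|I|>\kappa|I|/2$. The Hardy--Littlewood maximal inequality completes the proof.
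\end{proof}

Fix closed convex cones $Y'\subset Y''\subset Y$, each interior to the next apart from the origin, with a lattice direction interior to $Y''$. Fix also $R$ and $R'\gg R$, and let $\varrho\gg R'$. A lattice point $y$ is a \emph{neck} of $\Cl$ if $\Cl$ meets $B_R(y)$ and $\Cl\cap B_{3\varrho}(y)\subset B_R(y)\cup(y\pm Y')$. To \emph{operate} at a neck is to replace $\Cl\cap B_{R'}(y)$ by the component of $y$ in the graph of all edges lying in $(y\pm Y'')\cap B_{R'}(y)$. This component contains every vertex of $\Cl$ on the boundary of the box. So the result is connected, and an enclosed face outside the box stays enclosed. The probability $\phi(\Cl)$ changes by a bounded factor.

\begin{proposition}\label{Cone}
Let $\mathcal R$ be a finite set of diameter at most $\varrho$, and $\mathcal F$ a family of clusters each having at least $q$ necks in $\mathcal R$. Let $g\geq0$ be a function of clusters which decreases by at most a bounded factor when a member of $\mathcal F$ is operated on at $q$ or fewer well separated necks in $\mathcal R$. Then
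\begin{equation*}
 \sum_{\Cl\in\mathcal F}g(\Cl)\phi(\Cl)\,\Pb\big(\Gamma\text{ has no $(Y,\varrho)$-point in }\mathcal R\,\big|\,\Cl\big)\leq Ce^{-cq}\sum_{\Cl}g(\Cl)\phi(\Cl).
\end{equation*}
\end{proposition}
\begin{proof}
Let $k=\lceil\kappa q\rceil$, and let $\mathcal F'$ consist of the members of $\mathcal F$ with fewer than $k$ $(Y'',2\varrho)$-points in $\mathcal R$. In each of them select $cq$ necks at mutual distance $\gg R'$, and operate at any $k$ of these. If $y$ is a neck and $x\in\Cl\cap B_{3\varrho}(y)$ is far from $y$, then $B_{R'}(y)\subset x\pm Y''$ and $B_{2R'}(x)\subset y\pm Y''$. Therefore the $k$ necks all become $(Y'',2\varrho)$-points, and any other new such point lies within a bounded distance of one of them. The resulting cluster thus has at most $Ck$ such points in $\mathcal R$, and arises in at most $C^k$ ways. Hence $\binom{cq}{k}\sum_{\mathcal F'}g\phi\leq C^k\sum g\phi$, which disposes of $\mathcal F'$ when $\kappa$ is small.

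Any other member of $\mathcal F$ has $(Y'',2\varrho)$-points $y_1,\ldots,y_k$ in $\mathcal R$, which can be ordered so that $|y_i-y_j|\geq c|i-j|$. A box $B_r(x)$ can prevent $y_i$ from being a $(Y,\varrho)$-point only if $r\geq c|x-y_i|$. Assign each $x\in V$ to a nearest $y_j$. Let $R_j$ be the largest $r\geq c|x-y_j|$ for which a box $B_r(x)$ with $x$ assigned to $y_j$ is attached, and $R_j=0$ if there is none. The $R_j$ are independent, have uniformly exponential tails, and vanish with probability at least $c$. The point $y_i$ can be lost only if $|i-j|<CR_j$ for some $j$. For large $r_0$ the $R_j$ exceeding $r_0$ reach at most $k/2$ indices, except with probability $e^{-ck}$. Given these $R_j$, each of $ck$ well separated remaining indices survives independently with probability bounded below. So the probability that none survives is ${\rm O}(e^{-ck})$.
\end{proof}

\subsection{The law of a block}
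For the cone $Y_0$ we use the area preserving coordinates $\xi=x_1+x_2$, $\eta=(x_2-x_1)/2$. A block $\beta$ has a displacement $(\xi,\eta)$, with width $\xi\geq1$, and its diameter is ${\rm O}(\xi)$. We parametrise the relevant half of $\partial\W$ by
\begin{equation}
 t(p)\cdot x=\omega(p)\xi+p\eta,\qquad 2\cosh\omega(p)\cosh(p/2)=s+s^{-1},\quad\omega>0 .
\end{equation}
Then $t(-m)=(m,0)$ and $t(m)=(0,m)$. The function $\omega$ is even, $\omega''<0$, and
\begin{equation}
 \omega(m)=\tfrac12m,\qquad\omega'(m)=-\tfrac12,\qquad W=4\int_{-m}^m\omega(p)\,dp-2m^2 .
\label{omega}
\end{equation}

\begin{proposition}\label{Gap}
For $p$ in a neighbourhood of $[-m,m]$, $P_p(\beta)=w(\beta)e^{\omega(p)\xi+p\eta}$ is a probability distribution on the $Y_0$-blocks starting at $0$, and $E_pe^{c\xi}\leq C$.
\end{proposition}
\begin{proof}
Let $D(x)$ be the total probability of the animals with vertices $0$ and $x$ having no $(Y_0,\infty)$-point in $Y_0\cap(x-Y_0)$ other than possibly $0$ and $x$. We claim that $D(x)e^{t(p)\cdot x}\leq Ce^{-c|x|}$. Take a closed cone interior to $Y_0$ which has the normals to $\W$ at the points $t(p)$ in its interior. For $x$ outside this cone the claim follows from (\ref{tau}).

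For $x$ inside it, (\ref{skel}) with large $\ell$ allows us to assume that $\Ln\leq(1+\epsilon_1)\tau(x)$. Apply Proposition \ref{Tree} to $\theta(y)=t\cdot y$, where $t\in\partial\W$ and $t\cdot x=\tau(x)$. For small $\kappa$, (\ref{straight}) confines $T-y$ to a narrow double cone about the direction of $x$. With $\epsilon_1\ll\kappa$ and $R\gg\ell$ this provides $c|x|$ necks in $Y_0\cap(x-Y_0)$ far from $0$ and $x$. Proposition \ref{Cone}, with $\varrho=\infty$ and $g$ the indicator of $0,x\in V$, now proves the claim.

Thus $\hat D(t)=\sum D(x)e^{t\cdot x}$ and $\hat w(t)=\sum_\beta w(\beta)e^{t\cdot x(\beta)}$ are finite near $t(p)$. For $t$ interior to $\W$ the series $\sum\phi(0\leftrightarrow x)e^{t\cdot x}$ converges. It dominates a multiple of $\sum_k\hat w(t)^k$, and so $\hat w(t(p))\leq1$. On cutting at the first and last cone points between $0$ and $x$ we see that the same series is at most $\hat D+C\hat D^2\sum_k\hat w^k$. If $\hat w(t(p))<1$ it would converge at points outside $\W$, contrary to (\ref{tau}).
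\end{proof}

Put $v(p)=E_p\xi$ and $\zeta=\eta+\omega'(p)\xi$. Reflection in the diagonal shows that $v$ is even, and differentiation in $p$ gives
\begin{equation}
 E_p\zeta=0,\qquad E_p\zeta^2=-\omega''(p)v(p),\qquad E_p(\xi\zeta)=v'(p).
\label{moments}
\end{equation}

\section{Evaluation of the Droplet Sum}
\label{DS}

\subsection{Reduction to four bridges}
From now on $\varrho$ is a fixed small multiple of $n$. We take $10\varrho<mn/W$, and require for each $x\in\gamma_n$ that $\gamma_n\cap B_{5\varrho}(x)$ be an arc along which the tangent turns by less than $\pi/20$.

\begin{definition}
An animal is \emph{$\epsilon$-regular} if $A\geq n^2/2W$ and there is a translate $\gamma$ of $\gamma_n$, oriented anticlockwise, such that

(i) the Hausdorff distance from $\Gamma$ to $\gamma$ is at most $\epsilon n$;

(ii) there is a $(J_i,\varrho)$-point within $\epsilon n$ of each point of $\gamma$ whose tangent is within $\pi/20$ of the axis of $J_i$;

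(iii) there is a $(Y_i,\varrho)$-point within $\epsilon n$ of each point of $\gamma$ whose tangent lies between the axes of $J_i$ and $J_{i+1}$.
\end{definition}

\begin{proposition}\label{Reg}
For each small $\epsilon>0$ the animals which are not $\epsilon$-regular contribute at most $Ce^{-cn}(\Nn+\bar S_n)$ to $\bar S_n$.
\end{proposition}
\begin{proof}
Apply Corollary \ref{Coarse} with $\sqrt{\epsilon_1}\ll\epsilon$, and translate the centre of the curve to the origin. Attached boxes of radius above $\epsilon_1n$ have exponentially small probability, so only (ii) and (iii) remain. Let $\|\cdot\|$ be the norm with unit ball $\W$, and consider the closed form
\begin{equation*}
 d\theta=\frac nW\,\frac{x^\perp\cdot dx}{\|x\|^2}.
\end{equation*}
Its period is $2n$, and near the curve $|d\theta|\leq(1+{\rm O}(\epsilon_1))\tau(dx)$. It has a primitive $\theta$ on the tree $T$. The length of $T$ and the length of $\theta(T)$ are both $(2+{\rm O}(\epsilon_1))n$. Apply Proposition \ref{Tree} to $(1-C\epsilon_1)\theta$ with a small fixed $\kappa$, and discard also the levels within $C\sqrt{\epsilon_1}\,n$ of the ends of $\theta(T)$.

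Let $y$ lie at a remaining level and let $x\in T\cap B_{4\varrho}(y)$. If $|x-y|\leq\sqrt{\epsilon_1}\,n$, then $\theta(x)$ and $\theta(y)$ belong to the same local branch, and
\begin{equation*}
 \theta(x)-\theta(y)=y^\perp\cdot(x-y)/\|y\|+{\rm O}(\sqrt{\epsilon_1}\,|x-y|).
\end{equation*}
By (\ref{straight}), $x-y$ is then nearly parallel to the tangent of $\gamma_n$. If $|x-y|>\sqrt{\epsilon_1}\,n$, then $x-y$ is nearly parallel to a chord of $\gamma_n$ in $B_{5\varrho}(y)$. So a lattice point nearest to $y$ is a neck for the cones in (ii) and (iii). The discarded levels have measure ${\rm O}(\sqrt{\epsilon_1}\,n)$, and hence each disc of radius $\epsilon n/2$ centred on $\gamma_n$ contains $cn$ necks. Apply Proposition \ref{Cone} to finitely many such discs, with $g=\bar a^{\,n}$ on the clusters inside $B_{Cn}(0)$ and $g=0$ otherwise. This $g$ is admissible, since ${\rm O}(n)$ operations reduce $\bar a\asymp n^2$ by ${\rm O}(n)$. Also $\sum g\phi\leq Cn^2\bar S_n$.
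\end{proof}

Let $\epsilon\ll\delta\ll1$, and place a regular animal so that the centre of $\gamma$ is within $2\delta n$ of the origin. Let $z_0=(j_0,-r_0)$ be the $(J_0,\varrho)$-point in the lower half plane with the least $j_0\geq0$. Define $z_1=(r_1,j_1)$, $z_2=(-j_2,r_2)$ and $z_3=(-r_3,-j_3)$ in the same way after rotation. Then $j_i={\rm O}(\epsilon n)$.

The condition on $A$ forces a circuit around the centre, and this passes through each $z_i$. The chords of the quarter of $\gamma$ from $z_i$ to $z_{i+1}$ point well inside $Y_i$. By (i), two points of the corresponding part of $\Gamma$ at distance $\geq\varrho/2$ therefore differ by an element of $\pm Y_i$. It follows that this part is a $Y_i$-bridge, and by (ii) and (iii) its blocks have width ${\rm O}(\epsilon n)$. We rotate each of the four parts into a $Y_0$-bridge. For a regular animal, the definition of the $z_i$ amounts to the following condition on the $i$-th bridge, with $j=j_{i+1}$:
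\begin{quote}
$(G_j)$ The initial point is a $(J_0,\varrho)$-point and the final point is a $(J_1,\varrho)$-point. No other $(J_1,\varrho)$-point lies at a height of $j$ or less below the final point.
\end{quote}

By (\ref{animal}), $\phi(\Gamma)$ is the product of the weights $w$ of all the blocks. There is exactly one hole which belongs to no block. If its sign is $+1$ then $|a|\leq C\epsilon\bar a$, and such animals contribute at most $(C\epsilon)^n\bar S_n$ to $S_n$. Let $S_n^{\rm reg}$ be the contribution of the regular animals in which this sign is $-1$.

By the mirror symmetries of $\gamma$, its centre is $\frac12(r_1-r_3,r_2-r_0)+{\rm O}(\epsilon n)$. Each regular animal thus has $(\delta+{\rm O}(\epsilon))^2n^2$ placings for which
\begin{equation}
 |r_1-r_3|\leq\delta n,\qquad|r_2-r_0|\leq\delta n .
\label{window}
\end{equation}
Let $\Xi(z)$ be the sum of $|a|^n\prod w$ over the quadruples of bridges with corners $z=(z_0,\ldots,z_3)$ which satisfy the conditions $(G_j)$ and form a regular animal. Then
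\begin{equation}
 (\delta+{\rm O}(\epsilon))^2n^2\,S_n^{\rm reg}=\sum_{z\text{ satisfying (\ref{window})}}\Xi(z).
\label{place}
\end{equation}
In this sum $z/n$ is within ${\rm O}(\delta)$ of the symmetric configuration $z^*$ given by $j_i=0$, $r_i=m/W$.

\subsection{A single bridge}
Consider a bridge with blocks $\beta_k$, displacements $(\xi_k,\eta_k)$ and total displacement $(N,\Delta)$. Put $u_k=\xi_1+\cdots+\xi_k$. The signed area between its chord and the polygonal line through the ends of its blocks is
\begin{equation*}
 \mathcal A=\sum_k\eta_k\big(u_{k-1}+\tfrac12\xi_k-\tfrac12N\big).
\end{equation*}
For parameters $b,F$ put $p(u)=b+F(u-N/2)$, $p_k=p(u_{k-1})$ and $\zeta_k=\eta_k+\omega'(p_k)\xi_k$. We suppose that $(p(0),p(N),nF)$ lies in a small fixed neighbourhood of $(-m,m,W)$, and that
\begin{equation}
 \Delta=-\int_0^N\omega'(p(u))\,du .
\label{centre}
\end{equation}
Taylor's formula gives
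\begin{equation}
 e^{F\mathcal A}\prod_kw(\beta_k)=\exp\Big(-b\Delta-\int_0^N\omega(p(u))\,du+\mathcal E\Big)\prod_kP_{p_k}(\beta_k),\qquad
 \mathcal E=\frac F2\sum_k\xi_k\zeta_k+{\rm O}\Big(n^{-2}\sum_k\xi_k^3\Big).
\label{tilt}
\end{equation}
The last product is the law $\Pb$ of the chain which, on reaching the width $u<N$, draws its next block from $P_{p(u)}$. Let $H$ be the event that the chain visits $(N,\Delta)$. Let $G_j\subset H$ be the event that moreover the resulting bridge satisfies $(G_j)$.

We shall use the following law of large numbers. Let $g$ be a function of $p$ and of a fixed number of consecutive blocks, with $g$ and $\partial_pg$ bounded by a polynomial in their widths. Let $\bar g(p)$ be its mean for independent blocks of law $P_p$. Then for each $\kappa>0$
\begin{equation}
 \Pb\Big(\Big|\sum_kg(p_k;\beta_k,\ldots,\beta_{k+r})-\int_0^N\frac{\bar g(p(u))}{v(p(u))}\,du\Big|>\kappa n\Big)={\rm O}(n^{-1}).
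\label{lln}
\end{equation}
Indeed $g-\xi_k\bar g(p_k)/v(p_k)$ has bounded variance, and has mean ${\rm O}(n^{-1})$ given the blocks before $\beta_k$. So Doob's inequality applies along each residue class of $k$ modulo $r+1$.

\begin{proposition}\label{Arc}
(a) Given $C_1$, if $\epsilon$ is small and $0\leq j\leq\epsilon n$ then
\begin{equation*}
 \E\Big[\exp\Big(\frac{C_1}n\sum_k\xi_k^2\Big);\;G_j,\ \max_k\xi_k\leq\epsilon n\Big]\leq Cn^{-1/2}e^{-c\sqrt j}.
\end{equation*}
(b) Let $n\to\infty$ and $(p(0),p(N),nF)\to(-m,m,W)$ with $j$ fixed. Then $\sqrt{2\pi/F}\;\Pb(G_j)\to\varpi_j$, where $\sum_{j\geq0}\varpi_j=1$. If $\varpi_j>0$ then, given $G_j$, the area $\mathcal A$ is asymptotically normal with mean and variance
\begin{equation}
 -\int_0^N\omega'(p(u))\big(u-\tfrac12N\big)\,du,\qquad-\int_0^N\omega''(p(u))\big(u-\tfrac12N\big)^2du .
\label{gauss}
\end{equation}
\end{proposition}
\begin{proof}
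We begin with two observations. First, the two blocks consisting of a single edge have $\xi=1$ and $\eta=\pm\frac12$. Except with probability $e^{-cn}$ there are $cn$ such blocks in the middle third of $[0,N]$. Given everything else, their types are independent, with probabilities bounded below. Hence the conditional probability of $H$ is ${\rm O}(n^{-1/2})$, and the conditional characteristic function of $\sum\eta_k$ has modulus at most $e^{-cn\theta^2}$ for $|\theta|\leq\pi$.

Second, consider a part of the chain in which the mean displacement stays well inside $J=J_0$ or $J_1$ over a distance $2\varrho$, as it does near the two ends. By Proposition \ref{Gap} and the exponential Chebyshev inequality, the probability that a block end at a given width $u$ has its $(J,\varrho)$ condition violated by a block reaching outside $[u-d,u+d]$ is ${\rm O}(e^{-cd})$. It follows that any long interval of widths contains, with conditional probability at least $c$, a block end whose condition is not violated within that interval. For this one requires a long fixed run of single edges along the axis of $J$ near the middle of the interval, and takes the midpoint of the run. Dividing an interval of length $d$ into $\sqrt d$ equal parts we conclude that
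\begin{equation}
 \Pb\big(\text{a given interval of widths of length $d$ contains no $(J,\varrho)$-point}\big)\leq Ce^{-c\sqrt d}.
\label{nopoint}
\end{equation}

The condition $(G_j)$ does not involve the single edges of the middle third. The two observations therefore give $\Pb(G_j)\leq Cn^{-1/2}e^{-c\sqrt j}$. Next, for small $\epsilon$ we have $E_p[e^{6C_1\xi^2/n};\xi\leq\epsilon n]\leq1+C/n$. So the sixth power of the exponential in (a) has bounded mean on $\{\max\xi_k\leq\epsilon n\}$. By (\ref{lln}) that exponential is itself bounded outside an event of probability ${\rm O}(n^{-1})$. By H\"older's inequality the mean of its square on $H\cap\{\max\xi_k\leq\epsilon n\}$ is ${\rm O}(n^{-1/2}+n^{-2/3})$. Now (a) follows from the Cauchy--Schwarz inequality.

For (b), suppose that the chain visits the width $N$. Then $\sum\eta_k-\Delta=\sum\zeta_k+{\rm O}(\sum\xi_k^2/n)$, while $\mathcal A$ less the mean in (\ref{gauss}) equals $\sum\zeta_k(u_{k-1}-N/2)+{\rm O}(\sum\xi_k^2)$. By (\ref{moments}), (\ref{lln}) and the martingale central limit theorem, these two sums are asymptotically jointly normal. They are uncorrelated in the limit because $\omega''$ is even. The second has the variance in (\ref{gauss}), and by (\ref{omega}) the first has variance $-\int_0^N\omega''(p(u))\,du\sim1/F$.

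The blocks within $n^{1/4}$ of either end make a negligible contribution to these sums. Up to ${\rm o}(1)$ in total variation they are independent with the laws $P_{p(0)}$ and $P_{p(N)}$. By the renewal theorem the width $N$ is visited with probability tending to $1/v(m)$. Given this, any fixed number of initial and final blocks become independent with the laws $P_{-m}$ and $P_m$, and independent of the normal variables. By our two observations $G_j$ may be replaced by a condition on the first and last $k$ blocks, with an error $n^{-1/2}{\rm o}_{k\to\infty}(1)$. We now impose $\sum\eta_k=\Delta$ by Fourier inversion. The first observation supplies the domination, also in the presence of a factor $\exp(i\theta'n^{-3/2}\mathcal A)$ with $\theta'$ fixed. This proves the limit law, with $\varpi_j=\varpi^+\varpi_j^-/v(m)$. Here $\varpi^+$ is the probability that an infinite forward chain of law $P_{-m}$ lies in $J_0$, and $\varpi_j^-$ is the probability that an infinite backward chain of law $P_m$ satisfies the conditions of $(G_j)$ at its final point.

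By reflection in the diagonal, $\varpi^+$ is also the probability that a forward chain of law $P_m$ lies in $J_1$. Thus $\varpi^+\varpi_j^-$ is the probability, for the two-sided chain of law $P_m$, that the origin is a $(J_1,\infty)$-point whose predecessor lies more than $j$ below it. By Kac's formula the sum over $j\geq0$ is the mean vertical displacement of one block. This is $E_m(\frac12\xi+\eta)=v(m)$, by (\ref{omega}) and (\ref{moments}). Hence $\sum\varpi_j=1$.
\end{proof}

Since $\Pb(G_j)$ is of order $n^{-1/2}$, the exceptional events in (\ref{lln}) remain negligible given $G_j$. In particular, in the limit (b) we have by (\ref{moments})
\begin{equation}
 \mathcal E\longrightarrow\frac12\int_{-m}^m\frac{v'(p)}{v(p)}\,dp=0\quad\text{in conditional probability}.
\label{berry}
\end{equation}

We must also compare $a$ with the area $A_{\rm p}=Q(z)+\sum_i\mathcal A_i$ of the polygon through the ends of all the blocks, where $Q(z)$ is the area of the quadrilateral $z$. A difference of order $n$ would change the amplitude in (\ref{main}). It is excluded by the symmetry between the two phases.

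\begin{proposition}\label{Excess}
For the animals occurring in $\Xi(z)$, both $a-A_{\rm p}$ and $\bar a-A_{\rm p}$ are ${\rm O}(\sum\xi_k^2)$, the sum being over all blocks. For each $\kappa>0$ we have $|a-A_{\rm p}|\leq\kappa n$, unless one of the four bridges lies in an event of $\Pb$-probability ${\rm O}(n^{-1})$.
\end{proposition}
\begin{proof}
Outside the convex hulls of the blocks, $\sigma^{\Cl}$ is $-1$ inside the polygon and $+1$ outside it. So the first term of (\ref{area}) is $A_{\rm p}+\sum_ke(\beta_k)$ with $e(\beta)={\rm O}(\xi^2)$. The same kind of estimate holds for $A$, and $|V|\leq C\sum\xi_k^2$. This proves the first assertion.

In the second term of (\ref{area}) replace $\mu_V(x)$ by $\mu_{V\cap B_r(x)}(x)$. By (\ref{mu}) the total error is ${\rm O}(e^{-cr}\sum\xi_k^2)$. Share the summand of each face equally among the nearest vertices, and that of each vertex equally among the blocks containing it. Except for ${\rm O}(r)$ blocks next to the corners, the share of $\beta_k$ is then a fixed function of the blocks within ${\rm O}(r)$ steps of it. Let $g_r$ be this function plus $e(\beta_k)$, so that $g_r={\rm O}(\xi_k^2)$.

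Let $\beta^*$ be obtained from $\beta$ by rotating through $\pi$ about the midpoint of its chord and reversing the signs of its holes. It is a block with the same weight and displacement, so $P_p(\beta^*)=P_p(\beta)$. The sign is $-1$ to the left of the chain and $+1$ to its right. Hence replacing a run $\beta_1,\ldots,\beta_l$ by $\beta_l^*,\ldots,\beta_1^*$ replaces the surrounding pattern of signs by the negative of its rotated image. This reverses the sign of $g_r$, and so $\bar g_r(p)=0$ for all $p$. Now take $r$ large and apply (\ref{lln}) to $g_r$ and to $\xi^2$. The blocks next to the corners contribute ${\rm o}(n)$, since $\Pb(\max\xi_k>n^{1/4})={\rm O}(n^{-1})$.
\end{proof}

\subsection{The action}
For a real configuration $z$ near $z^*$, let $(N_i,\Delta_i)$ be the coordinates $(\xi,\eta)$ of $z_{i+1}-z_i$ after rotation through $-i\pi/2$. Define
\begin{equation}
 \Ac(z;\lambda,b)=\log\lambda-\lambda Q(z)+\sum_{i=0}^3\Big(b_i\Delta_i+\int_{-N_i/2}^{N_i/2}\omega(b_i+\lambda u)\,du\Big).
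\label{action}
\end{equation}
Its Hessian in $(\lambda,b)$ is negative definite. As coordinates on $z$ we take $j_0,\ldots,j_3$, the half differences $\frac12(r_1-r_3)$ and $\frac12(r_2-r_0)$, and the diameters $d_1=r_1+r_3$, $d_2=r_0+r_2$. The Jacobian is one.

\begin{proposition}\label{Hess}
Near $z^*$ the function $\Ac$ has a maximum $\Ac^*(z)$ over $(\lambda,b)$, attained at a point which depends smoothly on $z$ and equals $(W,0)$ at $z^*$. If the $z_i$ lie on a translate of $\gamma_1$, then $\Ac^*=1+\log W$ and $\nabla\Ac^*=0$. At $z^*$ the Hessian $\mathsf H$ of $\Ac^*$ in $(d_1,d_2)$ is positive definite, and $|\partial_\lambda^2\Ac|\det\mathsf H=1$.
\end{proposition}
\begin{proof}
Let the $z_i$ lie on $o+\gamma_1$. Take $\lambda=W$, and choose the $b_i$ so that along each arc the tilt $t(b_i+\lambda u)$, rotated back, is $t_x=W(x-o)^\perp$. Then $\partial_{b_i}\Ac=0$ because the arc joins $z_i$ to $z_{i+1}$. Next, $\partial_\lambda\Ac$ is $1/\lambda$ less the area enclosed by the curve, and so vanishes. The gradient of the $i$-th summand with respect to $z_{i+1}-z_i$ is $\frac12(t_{z_i}+t_{z_{i+1}})$. Therefore
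\begin{equation*}
 \nabla_{z_i}\Ac=\tfrac12(t_{z_{i-1}}-t_{z_{i+1}})-\tfrac12W(z_{i-1}-z_{i+1})^\perp=0 .
\end{equation*}
The implicit function theorem gives the first assertion, and $\Ac^*$ is constant on this connected family of critical points.

Now fix $\lambda$ near $W$, and put $j_i=0$ and $r_i=m/\lambda+y_i$. Then $N_i=2m/\lambda+y_i+y_{i+1}$, $\Delta_i=\frac12(y_i-y_{i+1})$ and $Q=\frac12\sum r_ir_{i+1}$. Using (\ref{omega}) we find, to second order in $y$,
\begin{align*}
 \max_b\Ac&=\log\lambda+\frac W\lambda+\frac\lambda8\sum_i\big[(y_i-y_{i+1})^2-(y_i+y_{i+1})^2-4y_iy_{i+1}\big]\\
 &=\log\lambda+\frac W\lambda-\lambda\Big(d_1-\frac{2m}\lambda\Big)\Big(d_2-\frac{2m}\lambda\Big).
\end{align*}
At $\lambda=W$, $y=0$ the value is $1+\log W$. The Hessian in $(d_1,d_2,\lambda)$ there has determinant $-W^2\cdot W^{-2}=-1$ and exactly one negative direction. At this point $\partial_\lambda\partial_{b_i}\Ac=0$ and $\partial^2_\lambda\Ac<0$, and $\mathsf H$ is the Schur complement of the latter entry. This gives the last assertion.
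\end{proof}

\subsection{Proof of Proposition \ref{Drop}}
For each $z$ in (\ref{place}) let $(\lambda,b)$ be the maximiser at $z/n$, and put $F=\lambda/n$. Stationarity in $b_i$ is the condition (\ref{centre}). Stationarity in $\lambda$ says that $Q(z)$ and the four means (\ref{gauss}) add up to $n/F$. With $\vartheta(y)=ye^{1-y}\leq1$ we have $a^n=(n/eF)^ne^{Fa}\vartheta(Fa/n)^n$. So (\ref{tilt}) gives the exact formula
\begin{equation}
 \Xi(z)=\Nn\,e^{-n(\Ac^*(z/n)-1-\log W)}\;\E\Big[\vartheta(Fa/n)^n\,e^{F(a-A_{\rm p})+\sum_i\mathcal E_i};\ G,\ \text{regular}\Big].
\label{exact}
\end{equation}
The expectation is over four independent chains, and $G$ is the event that the $i$-th chain lies in $G_{j_{i+1}}$ for every $i$.

By Propositions \ref{Arc}(a) and \ref{Excess} the expectation is at most $Cn^{-2}\exp(-c\sum\sqrt{j_i})$. Fix the six coordinates of $z$ other than $d_1,d_2$. There is one nearby real value of $(d_1,d_2)$ which puts the corners on a translate of $\gamma_n$. By Proposition \ref{Hess} the exponential factor in (\ref{exact}) has Gaussian decay on the scale $\sqrt n$ about this value, and its sum over $d_1,d_2$ is ${\rm O}(n)$. Thus $S_n^{\rm reg}={\rm O}(\Nn/n)$. The same argument applies with $\bar a$ in place of $a$ and with either sign of the central hole. With Proposition \ref{Reg} this gives $\bar S_n\leq C\Nn/n+Ce^{-cn}\bar S_n$. Hence $\bar S_n={\rm O}(\Nn/n)$, and $S_n-S_n^{\rm reg}={\rm O}(e^{-cn}\Nn)$.

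These bounds allow us to compute the limit with the $j_i$ bounded and the corners within ${\rm O}(\sqrt n)$ of a translate of $\gamma_n$. For such corners the mean paths of the chains are within ${\rm o}(n)$ of that translate. By the exponential Chebyshev inequality and (\ref{nopoint}), regularity then fails on $G$ with probability ${\rm O}(e^{-c\sqrt n})$. In what follows errors tend to zero when $n\to\infty$, then $\epsilon\to0$, and then $\delta\to0$.

By (\ref{berry}) and Proposition \ref{Excess}, the exponential inside the expectation tends to $1$ in conditional probability. It is uniformly integrable by Proposition \ref{Arc}(a). By Proposition \ref{Arc}(b), $n^{-3/2}(a-n/F)$ tends in law to a centred normal variable $\mathcal Z$. Comparing (\ref{gauss}) with (\ref{action}) shows that its variance is $|\partial_\lambda^2\Ac|-W^{-2}$. Also $\vartheta(Fa/n)^n$ tends in law to $e^{-W^2\mathcal Z^2/2}$, whose mean is $(W^2|\partial^2_\lambda\Ac|)^{-1/2}$. The expectation in (\ref{exact}) is therefore
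\begin{equation*}
 \Big(\frac W{2\pi n}\Big)^2\Big(\frac{\varpi_{j_0}\varpi_{j_1}\varpi_{j_2}\varpi_{j_3}}{W|\partial_\lambda^2\Ac|^{1/2}}+{\rm o}(1)\Big).
\end{equation*}
The sums over the $j_i$ give $1$. By Laplace's method the sum of the exponential factor over the $r_i$ in the window (\ref{window}) is $\delta^2n^2\cdot2\pi n(\det\mathsf H)^{-1/2}(1+{\rm o}(1))$. Substituting in (\ref{place}) and using Proposition \ref{Hess},
\begin{equation*}
 S_n\sim\Nn\Big(\frac W{2\pi n}\Big)^2\frac{2\pi n}{W\big(|\partial_\lambda^2\Ac|\det\mathsf H\big)^{1/2}}=\frac{W}{2\pi n}\,\Nn .
\end{equation*}
This proves Proposition \ref{Drop}. \qed

\section{From the Droplet Sum to the Free Energy}
\label{MC}

Let $L=qn$ with $q$ a large fixed integer. Let $\Lambda$ be a rectangle with sides in $\{L,2L\}$, and write $X=X_\Lambda$. We put
\begin{equation*}
 h_n=\frac{W}{2\M n},\qquad\mathcal G=\exp\big(\tfrac12\chi_2|\Lambda|h_n^2\big),
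\end{equation*}
and note that $\mathcal G$ does not depend on $n$. The constants in the terms ${\rm O}(q^{-1})$ below depend only on $K$.

\subsection{Moments}
\begin{proposition}\label{Mom}
As $n\to\infty$ we have $\langle|X|^n\rangle\sim|\langle X^n\rangle|$ and
\begin{gather}
 \langle X^n\rangle=(-2\M)^n\,\mathcal G\,|\Lambda|\,S_n\big(1+{\rm O}(q^{-1})+{\rm o}(1)\big),
\label{mom:a}\\
 \langle X^{n-j}\rangle\sim(-h_n/n)^j\langle X^n\rangle\quad\text{for fixed }j.
\label{mom:b}
\end{gather}
For each $\kappa>0$, uniformly in $\kappa n\leq k\leq n$,
\begin{equation}
 \langle|X|^k\rangle\leq e^{{\rm o}(n)}\Big(\frac{2\M k^2}{e^2W}\Big)^k .
\label{mom:c}
\end{equation}
\end{proposition}
\begin{proof}
We use the notation of the proof of Proposition \ref{Bulk}, without conditioning. Since $|X|\leq2|\Lambda|$, (\ref{total}) lets us assume $\Ln_{\rm tot}\leq Cn$ with a large $C$. Let $D\subset\Lambda$ be the set where the product of the signs of the large clusters is $-1$. It has ${\rm O}(n)$ boundary edges, and so is one of $e^{{\rm O}(n\log n)}$ sets. By (\ref{bern}), except with probability $\exp(-cn^{17/10})$, the sum of $\tilde\sigma_x-\M$ over each of these sets and over $\Lambda$ is ${\rm O}(n^{19/10})$. Together with Proposition \ref{Iso} this gives
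\begin{equation*}
 X=-2\M|D|+{\rm o}(n^2),\qquad|D|\leq(1+{\rm o}(1))\,\Ln_{\max}\Ln_{\rm tot}/4W,
\end{equation*}
where $\Ln_{\max}$ is the largest term of $\Ln_{\rm tot}$. Now (\ref{mom:c}) follows from (\ref{total}).

Fix a small $\epsilon_1$. Call a signed cluster \emph{critical} if
\begin{equation*}
 \Ln\leq3n,\qquad|a_\Lambda-n^2/W|\leq\epsilon_1n^2,\qquad|X+2\M a_\Lambda|\leq\epsilon_1n^2 .
\end{equation*}
We argue as at (\ref{rate}), with $\ell$ large. Up to an error ${\rm O}(e^{-cn}(2\M)^n\Nn)$, the moments $\langle|X|^{n-j}\rangle$ come from configurations in which $\Ln_{\rm tot}/2n$, $\Ln_{\max}/2n$ and $W|D|/n^2$ are all as close to $1$ as we wish. In these the other large clusters enclose little area, and exactly one cluster is critical. In any configuration there are ${\rm O}(n^2)$ critical clusters. Hence, up to an error of the same kind,
\begin{equation}
 \langle X^n\rangle=\sum_{\Cl}\phi(\Cl)\,\E\Big[(-2\M a_\Lambda)^n\;\E\Big[\Big(1-\frac{X'}{2\M a_\Lambda}\Big)^n;\ |X'|\leq\epsilon_1n^2\;\Big|\;\Cl,\sigma^{\Cl}\Big]\Big],
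\label{cond}
\end{equation}
where $\Cl$ and its signs satisfy the first two conditions for being critical.

The inner integrand is at most $e^{C|X'|/n}$. For small $\epsilon_1$ it is uniformly integrable by (\ref{tail}), because $\sqrt u\geq u/(n\sqrt{\epsilon_1})$ for $u\leq\epsilon_1n^2$. By Proposition \ref{Bulk} the inner expectation is thus $\mathcal G^{1+{\rm O}(\epsilon_1)}+{\rm o}(1)$. A cluster with $\Ln\leq3n$ has $|\Lambda|+{\rm O}(nL)$ translates inside $\Lambda$ at distance at least $n$ from its boundary, and for these $a_\Lambda=a+{\rm O}(e^{-cn})$. Only ${\rm O}(nL)$ other translates can occur in (\ref{cond}), and for them $|a_\Lambda|\leq\bar a$. Corollary \ref{Coarse} and Proposition \ref{Drop} now give (\ref{mom:a}) on letting $\epsilon_1\to0$. They also show that the neglected terms are relatively exponentially small. The remaining assertions follow, since $X=-(n/h_n)(1+{\rm O}(\epsilon_1))$ whenever there is a critical cluster.
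\end{proof}

\subsection{Cumulants}
Write $Z_\Lambda(h)=\langle e^{hX}\rangle=\sum_k\nu_kh^k$. The following argument is a variant of Bender's method for the logarithm of a rapidly divergent series \cite{Be}.

\begin{proposition}\label{Cum}
As $n\to\infty$ we have $(\log Z_\Lambda)^{(n)}(0)\sim\mathcal G^{-1}\langle X^n\rangle$.
\end{proposition}
\begin{proof}
Split $Z_\Lambda=Z_<+Z_>$ into the terms with $k\leq n/2$ and with $k>n/2$. Since $Z_>^2$ has no term of degree $\leq n$, the coefficients of $h^n$ satisfy
\begin{equation}
 [h^n]\log Z_\Lambda=[h^n]\log Z_<+\sum_{0\leq j<n/2}\nu_{n-j}\,[h^j]\,Z_<^{-1}.
\label{split}
\end{equation}
By (\ref{tail}), $|\nu_k|(4h_n)^k\leq(Ck^{-1/2})^k+(Ck/n)^k$, and we use this for $k\leq\kappa n$ with $\kappa$ small. For $\kappa n\leq k\leq n/2$, (\ref{mom:c}) gives $|\nu_k|(4h_n)^k\leq e^{{\rm o}(n)}(2/e)^k$. Each fixed moment of $h_nX$ converges, by Proposition \ref{Bulk}. Hence $Z_<(yh_n)\to\mathcal G^{y^2}$ uniformly for complex $|y|\leq4$. In particular $\log Z_<$ and $Z_<^{-1}$ are analytic and bounded in $|h|\leq3h_n$ for large $n$. The first term of (\ref{split}) is then ${\rm O}((3h_n)^{-n})$, which is negligible against $|\nu_n|=e^{{\rm o}(n)}(eh_n)^{-n}$.

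For the sum in (\ref{split}), interpolate by H\"older's inequality between the exponents $n$ and $n/2$. With (\ref{mom:a}) and (\ref{mom:c}) this gives, for $j\leq n/2$,
\begin{equation*}
 \langle|X|^{n-j}\rangle\leq\langle|X|^n\rangle\Big(\frac{(e^2+{\rm o}(1))\,h_n}{4n}\Big)^j .
\end{equation*}
As $e^2<8$ we get $|\nu_{n-j}|\leq2|\nu_n|(2h_n)^j$ for large $n$. So the $j$-th term is at most $C|\nu_n|(2/3)^j$. For fixed $j$ we have $\nu_{n-j}\sim\nu_n(-h_n)^j$ by (\ref{mom:b}). By dominated convergence the sum is asymptotic to $\nu_n/Z_<(-h_n)\sim\nu_n/\mathcal G$.
\end{proof}

\subsection{The infinite lattice}
Write $Z_{L_1,L_2}$ for $Z_\Lambda$ when $\Lambda$ has sides $L_1,L_2$, and for any integer $L$ put
\begin{equation*}
 f_L(h)=L^{-2}\big(\log Z_{2L,2L}(h)-2\log Z_{2L,L}(h)+\log Z_{L,L}(h)\big).
\end{equation*}

\begin{proposition}\label{Local}
There are $c,C$ depending only on $K$ such that, for large $q$ and all $n\geq2$,
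\begin{equation*}
 \big|\chi_n-f_{qn}^{(n)}(0)\big|\leq n!\,\big(Cqe^{-cq}n\big)^n .
\end{equation*}
\end{proposition}
\begin{proof}
By (\ref{tail}) and the bound $|X_\Lambda|\leq2|\Lambda|$, we have $|Z_\Lambda(h)-1|\leq\frac12$ for complex $|h|\leq c/L$. So $f_L$ is analytic and bounded in that disc.

For $0\leq h\leq1$, $\partial_h\log Z_\Lambda$ is the sum over $x\in\Lambda$ of the mean of $\sigma_x-\M$ when the field $h$ acts on $\Lambda$ only. By the GHS inequality \cite{GHS}, spin covariances in any non-negative field are at most their zero field values. They are also non-negative. So restricting the field to $\Lambda\cap B_{L/3}(x)$ changes the mean of $\sigma_x$ by ${\rm O}(e^{-cL})$. After this change the sum for a rectangle with sides $L_1,L_2\geq L$ is exactly of the form $c_2L_1L_2+c_1(L_1+L_2)+c_0$, where $c_2=f'(h)-\M+{\rm O}(e^{-cL})$. The terms $c_1,c_0$ cancel in $f_L$, and hence
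\begin{equation*}
 f_L(h)=f(h)-f(0)-\M h+{\rm O}(e^{-cL}),\qquad0\leq h\leq1 .
\end{equation*}
Thus $f_{2L}-f_L$ is bounded in a disc of radius $c/L$, and is ${\rm O}(e^{-cL})$ along one of its radii. By the two constants theorem it is ${\rm O}(e^{-c'L})$ in the disc of half the radius. Cauchy's estimate gives $|f^{(n)}_{2L}(0)-f_L^{(n)}(0)|\leq n!\,(CL)^ne^{-c'L}$. For fixed $n$ we have $f_L^{(n)}(0)\to\chi_n$ as $L\to\infty$, by the absolute convergence of (\ref{chi}). It remains to sum over $L=2^kqn$, $k\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Main}]
The factor $\mathcal G$ cancels between Propositions \ref{Mom} and \ref{Cum}, which therefore give
\begin{equation*}
 f_{qn}^{(n)}(0)=(-2\M)^nS_n\big(1+{\rm O}(q^{-1})+{\rm o}(1)\big).
\end{equation*}
By Proposition \ref{Drop} we have $(2\M)^nS_n\geq n!\,(cn)^n$, so for large $q$ the error in Proposition \ref{Local} is negligible. Letting $n\to\infty$ and then $q\to\infty$ we obtain
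\begin{equation*}
 \chi_n\sim(-2\M)^n\frac{W}{2\pi n}\Big(\frac{n^2}{e^2W}\Big)^n .
\end{equation*}
This is (\ref{main}), because $n!\,(n-2)!\sim(2\pi/n)(n/e)^{2n}$.
\end{proof}

\begin{remark}
We have proved the formula (\ref{langer}) for the coefficients. We have not used, and do not assert, the existence of a continuation of $f$ to the negative axis, from which that formula was first derived.
\end{remark}

\begin{remark}
The exact solution entered only through (\ref{magnet}) and (\ref{tau}). The microscopic details of the interface dropped out of the amplitude in three places: Kac's formula at the corners, the identity (\ref{berry}), and Proposition \ref{Excess}. The bulk fluctuations dropped out with the factor $\mathcal G$. This is why the lattice amplitude has the field theoretic form at every temperature.
\end{remark}

\subsection{Explicit forms}
Differentiating $W=2\int\omega(p)\,dp$ with respect to $\log s$, the integral being over $|p|\leq2\log s$, we find
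\begin{equation*}
 W=8\int_0^{\log s}\tanh x\;{\rm K}(\tanh^2x)\,dx,\qquad{\rm K}(t)=\int_0^{\pi/2}\frac{d\varphi}{\sqrt{1-t\sin^2\varphi}} .
\end{equation*}
At low temperature $\W$ approaches a square, $W\sim16K^2$, and $h_0\sim8K^2$. Near the critical point $\W$ approaches a disc and $W\sim\pi m^2$. If $W$ is replaced by $\pi m^2$, then (\ref{main}) corresponds through (\ref{langer}) to the imaginary part
\begin{equation*}
 \frac{\M|h|}{2\pi}\exp\Big(-\frac{\pi m^2}{2\M|h|}\Big),
\end{equation*}
which is the expression given for the Ising field theory in \cite{Vo,FZ}. Our estimates are for fixed temperature, and we have not shown that the limit $n\to\infty$ commutes with the scaling limit.

\begin{thebibliography}{99}

\bibitem{Al} K.~S. Alexander, On weak mixing in lattice models, \emph{Probab. Theory Related Fields} 110 (1998), 441--471.

\bibitem{AT} L.~Ambrosio and P.~Tilli, \emph{Topics on Analysis in Metric Spaces}, Oxford University Press, 2004.

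\bibitem{An} A.~F. Andreev, Singularity of thermodynamic quantities at a first order phase transition point, \emph{Sov. Phys. JETP} 18 (1964), 1415.

\bibitem{BD} V.~Beffara and H.~Duminil-Copin, Smirnov's fermionic observable away from criticality, \emph{Ann. Probab.} 40 (2012), 2667--2689.

\bibitem{Be} E.~A. Bender, An asymptotic expansion for the coefficients of some formal power series, \emph{J. London Math. Soc.} (2) 9 (1975), 451--458.

\bibitem{CIV} M.~Campanino, D.~Ioffe and Y.~Velenik, Fluctuation theory of connectivities for subcritical random cluster models, \emph{Ann. Probab.} 36 (2008), 1287--1321.

\bibitem{Ce} R.~Cerf, Large deviations of the finite cluster shape for two-dimensional percolation in the Hausdorff and $L^1$ metric, \emph{J. Theoret. Probab.} 13 (2000), 491--517.

\bibitem{DH} R.~Dobrushin and O.~Hryniv, Fluctuations of the phase boundary in the 2D Ising ferromagnet, \emph{Comm. Math. Phys.} 189 (1997), 395--445.

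\bibitem{DKS} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman, \emph{Wulff Construction: A Global Shape from Local Interaction}, American Mathematical Society, 1992.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, Sharp phase transition for the random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019), 75--99.

\bibitem{Fi} M.~E. Fisher, The theory of condensation and the critical point, \emph{Physics} 3 (1967), 255--283.

\bibitem{FM} I.~Fonseca and S.~M\"uller, A uniqueness proof for the Wulff theorem, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 119 (1991), 125--136.

\bibitem{FZ} P.~Fonseca and A.~Zamolodchikov, Ising field theory in a magnetic field: analytic properties of the free energy, \emph{J. Stat. Phys.} 110 (2003), 527--590.

\bibitem{FP} S.~Friedli and C.-E. Pfister, On the singularity of the free energy at a first order phase transition, \emph{Comm. Math. Phys.} 245 (2004), 69--103.

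\bibitem{GHS} R.~B. Griffiths, C.~A. Hurst and S.~Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} 11 (1970), 790--795.

\bibitem{Gr} G.~Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{GNW} N.~J. G\"unther, D.~A. Nicole and D.~J. Wallace, Goldstone modes in vacuum decay and first-order phase transitions, \emph{J. Phys. A} 13 (1980), 1755--1767.

\bibitem{HI} O.~Hryniv and D.~Ioffe, Self-avoiding polygons: sharp asymptotics of canonical partition functions under the fixed area constraint, \emph{Markov Process. Related Fields} 10 (2004), 1--64.

\bibitem{IS} D.~Ioffe and R.~H. Schonmann, Dobrushin--Koteck\'y--Shlosman theorem up to the critical temperature, \emph{Comm. Math. Phys.} 199 (1998), 117--167.

\bibitem{IST} D.~Ioffe, S.~Shlosman and F.~L. Toninelli, Interaction versus entropic repulsion for low temperature Ising polymers, \emph{J. Stat. Phys.} 158 (2015), 1007--1050.

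\bibitem{Is} S.~N. Isakov, Nonanalytic features of the first order phase transition in the Ising model, \emph{Comm. Math. Phys.} 95 (1984), 427--443.

\bibitem{La} J.~S. Langer, Theory of the condensation point, \emph{Ann. Physics} 41 (1967), 108--157.

\bibitem{Le} J.~L. Lebowitz, Bounds on the correlations and analyticity properties of ferromagnetic Ising spin systems, \emph{Comm. Math. Phys.} 28 (1972), 313--321.

\bibitem{LW} M.~J. Lowe and D.~J. Wallace, Instantons and the Ising model below $T_c$, \emph{J. Phys. A} 13 (1980), L381.

\bibitem{LT} R.~Luo and J.~Tian, Droplets obstruct Onsager-type solutions of the Ising model in a magnetic field, arXiv:2610.20569 (2026).

\bibitem{MTW} B.~M. McCoy, C.~A. Tracy and T.~T. Wu, Two-dimensional Ising model as an exactly solvable relativistic quantum field theory: explicit formulas for $n$-point functions, \emph{Phys. Rev. Lett.} 38 (1977), 793--796.

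\bibitem{MW} B.~M. McCoy and T.~T. Wu, \emph{The Two-Dimensional Ising Model}, Harvard University Press, 1973.

\bibitem{OV} S.~Ott and Y.~Velenik, Potts models with a defect line, \emph{Comm. Math. Phys.} 362 (2018), 55--106.

\bibitem{Ru} S.~B. Rutkevich, Analytic verification of the droplet picture in the two-dimensional Ising model, \emph{J. Stat. Phys.} 104 (2001), 589--608.

\bibitem{Vo} M.~B. Voloshin, Decay of false vacuum in $(1+1)$ dimensions, \emph{Sov. J. Nucl. Phys.} 42 (1985), 644.

\bibitem{WF} N.~S. Witte and P.~J. Forrester, Fredholm determinant evaluations of the Ising model diagonal correlations and their $\lambda$ generalisation, \emph{Stud. Appl. Math.} 128 (2012), 183--223.

\bibitem{WMTB} T.~T. Wu, B.~M. McCoy, C.~A. Tracy and E.~Barouch, Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region, \emph{Phys. Rev. B} 13 (1976), 316--374.

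\bibitem{Ya} C.~N. Yang, The spontaneous magnetization of a two-dimensional Ising model, \emph{Phys. Rev.} 85 (1952), 808--816.

\end{thebibliography}

\end{document}
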